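# Direct products in a measure equivalence class: lattices, unique factorization and cancellation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all direct products of countable groups that are measure equivalent to a discrete subgroup Γ of a product $G_1\times\dots\times G_n$. The $G_i$ may be groups in Drimbe's class $\mathscr M$, biexact groups, acylindrically hyperbolic groups, locally compact convergence groups, simple algebraic groups, or certain wreath products with arbitrary base. The group Γ is not assumed to be a product or a lattice. We show that every product decomposition in its measure equivalence class comes from realizing Γ as a lattice in a product. This contains and extends the factorization theorems of Monod–Shalom, Sako, Drimbe and Ding–Drimbe. We also prove a cancellation theorem with arbitrary cofactors.

## 1. Introduction

### Known results

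Write $\sim$ for measure equivalence, and suppose that $\Gamma_1\times\dots\times\Gamma_n\sim\Lambda_1\times\dots\times\Lambda_m$ with all groups infinite.

* Monod and Shalom [MS, Theorem 1.16] proved that $m\le n$, and that the factors match when $m=n$, for torsion-free groups with the $\Gamma_i$ in a class defined by bounded cohomology. Sako [Sa] proved this for nonamenable biexact $\Gamma_i$.
* Drimbe [Dr, Theorem A] proved it when the $\Gamma_i$ lie in his class $\mathscr M$ and the $\Lambda_j$ are icc.
* For icc $\Lambda_j$ and any $m$, the $\Lambda_j$ are known to be measure equivalent to the subproducts given by a partition of $\{1,\dots,n\}$ in three cases. These are when all $\Gamma_i$ are nonelementary hyperbolic [DHI], all lie in $\mathscr M$ [Dr, Theorem B], or all are nonamenable biexact [DD, Theorem A].

Drimbe and Vaes [DV] proved an analogue for stably solid factors and the coarser relation of W\*-correlation. Drimbe and Houdayer [DH] treated Zariski dense discrete subgroups of simple groups in characteristic zero, but for isomorphisms between *product equivalence relations*, which a measure equivalence does not provide. Uniqueness for infinite direct sums is known when all summands on both sides are nonamenable biexact [DD], or all are icc groups in Monod and Shalom's class $\mathcal C$ [ITD].

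Each of these factorization theorems starts from a direct product whose factors belong to one class. We remove both restrictions and add new classes.

### New results

A countable group is in $\mathcal C$ if it has a mixing unitary representation with nonzero $H^2_b$. This class contains all countable acylindrically hyperbolic groups [Os, §8]. The properties of biexact groups and of $\mathscr M$ that we use are recalled in Section 3.

**Definition.** A homomorphism $\rho:\Gamma\to G$ from a countable group to a locally compact second countable (lcsc) group has *type*

* **(a)** if ρ is onto and $G$ is a countable group that is either in $\mathscr M$ or nonamenable and biexact;
* **(b)** if ρ is onto and $G\in\mathcal C$;
* **(c)** if $G$ has a convergence action on a nonempty compact metrizable space $K$ on which $\rho(\Gamma)$ preserves no probability measure;
* **(d)** if $G=\mathbf G(k)$, where $k$ is a local field and $\mathbf G$ is connected, semisimple and almost $k$-simple, and $\rho(\Gamma)$ is Zariski dense and not relatively compact;
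* **(e)** if ρ is onto and $G=A\wr B$, where $A\ne1$ is any countable group and $B$ is a countable group admitting a homomorphism of type (b), (c) or (d).

In (c), the action is continuous, and every sequence tending to infinity in $G$ has a subsequence converging to a constant map, locally uniformly off one point.

A discrete subgroup $\Gamma<G_1\times\dots\times G_n$ is *admissible* if each projection $\rho_i:\Gamma\to G_i$ has one of these types, and $\Gamma\cap G_i$ is infinite for the coordinates of type (a). The last condition only excludes redundant coordinates: if it fails, deleting $G_i$ changes Γ by a finite normal subgroup.

For $S\subset\{1,\dots,n\}$, let $L_S$ be the closure of the projection of Γ to $\prod_{i\in S}G_i$, with $L_\emptyset=1$. We use measure equivalence of unimodular lcsc groups as in [BFS].

**Theorem A.** *Let $\Gamma<G_1\times\dots\times G_n$ be admissible, and let $\Lambda_1,\dots,\Lambda_m$ be arbitrary countable groups. Then $\Gamma\sim\Lambda_1\times\dots\times\Lambda_m$ if and only if there is a partition $\{1,\dots,n\}=S_1\sqcup\dots\sqcup S_m$, with empty parts allowed, such that*

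1. *Γ is a lattice in $L_{S_1}\times\dots\times L_{S_m}$, and*
2. *$\Lambda_j\sim L_{S_j}$ for every $j$.*

Call a countable group *basic* if it has an injective homomorphism of one of the five types with discrete image. Examples are:

* groups in $\mathscr M$ or $\mathcal C$, and nonamenable biexact groups;
* Zariski dense discrete subgroups of simple algebraic groups over local fields, of finite or infinite covolume;
* $A\wr B$, for any $A\neq1$ and any $B$ with an acylindrically hyperbolic quotient.

Every group with positive first $\ell^2$-Betti number is measure equivalent to a basic group. Indeed, its FC-centre is amenable and normal, hence finite by the Cheeger–Gromov theorem. The quotient is icc and lies in $\mathscr M$ by [Dr, Example 1.1(2)].

**Corollary B.** *Let each of $\Gamma_1,\dots,\Gamma_n$ be measure equivalent to a basic group, and let $\Lambda_1,\dots,\Lambda_m$ be arbitrary countably infinite groups. Then $\prod_i\Gamma_i\sim\prod_j\Lambda_j$ if and only if there is a partition into nonempty sets $S_1,\dots,S_m$ with $\Lambda_j\sim\prod_{i\in S_j}\Gamma_i$ for all $j$. In particular $m\le n$, and the factors match if $m=n$.*

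Drimbe's main theorem is the last sentence of Corollary B, for $\Gamma_i\in\mathscr M$ and icc $\Lambda_j$. The next corollary concerns groups that are not given as products.

**Corollary C.**

1. *If Γ is admissible and all $G_i$ are discrete, then Γ is measure equivalent to a product of $m$ infinite groups if and only if it is virtually such a product. For example, the Stallings–Bieri groups $\ker(F_2^n\to\mathbb Z)$, $n\ge2$, are not measure equivalent to a product of two infinite groups.*
2. *Let $G_1,G_2$ be noncompact connected simple Lie groups with trivial centre, and let $\Gamma<G_1\times G_2$ be discrete with dense projections. Then Γ is measure equivalent to a product of two infinite groups if and only if it is a lattice.*
3. *Every infinite finitely generated subgroup of $\mathrm{GL}_d(\overline{\mathbb Q})$ without infinite solvable normal subgroups is admissible up to finite index and finite kernel. So Theorem A describes all direct products in its measure equivalence class.*

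**Theorem D.**

1. *(Cancellation.) Let Γ be measure equivalent to a finite product of basic groups. For arbitrary countable groups $H,H'$,*
$$\Gamma\times H\sim\Gamma\times H'\iff H\sim H'.$$
2. *Let $(\Gamma_i)_{i\in I}$ and $(\Lambda_j)_{j\in J}$ be countable families of basic groups with $\bigoplus_i\Gamma_i\sim\bigoplus_j\Lambda_j$. Then there is a bijection $s:I\to J$ with $\Gamma_i\sim\Lambda_{s(i)}$ for all $i$.*

I know of no earlier statement of Theorem D(1), even for $\Gamma=F_2$. It fails for $\Gamma=\mathbb Z$ and for $\Gamma=\bigoplus_{\mathbb N}F_2$. Irreducible lattices show that locally compact factors are needed in Theorem A. We do not address tensor decompositions of $L(\Lambda)$, which [Dr] also studies.

### Method and credit

Section 3 adapts known techniques to prove a dichotomy for commuting normal subgroups. They come from [Sa, DD] for biexact groups, from [Po, Dr] for $\mathscr M$, from [BM, MS] for $\mathcal C$, and from [BO, §15.3] for wreath products. For types (c) and (d) we use Furstenberg's lemma and ideas of [Zi, BIP].

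Section 4 uses the flip of Isono and Marrakchi [IM], as do [Dr, DD], here applied directly to couplings. The new steps are Lemma 4.1, the lattice criterion in Proposition 5.1, and the diagonal quotient in Proposition 6.2.

## 2. Bounded and amenable subgroups

Maps are measurable, and identities hold almost everywhere. A *coupling* of countable groups Γ and Λ is a nonzero standard σ-finite measure space $(\Omega,\mu)$ with commuting free measure-preserving actions, each having a fundamental domain of finite measure. Couplings can be composed, and almost every ergodic component of a coupling is a coupling [Fu, §2].

For a unimodular lcsc group $L$, the fundamental domain condition is replaced by $\Omega\cong Y\times L$ as an $L$-space, with $Y$ of finite measure. Measure equivalence is transitive and compatible with finite products, and a lattice is measure equivalent to its ambient group [BFS].

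Fix a coupling Ω of Γ and Λ, and a homomorphism $\rho:\Gamma\to G$ to an lcsc group. Put $X=\Omega/\Gamma$. A map Φ from Ω to a $G$-space is *equivariant* if $\Phi(\gamma\omega)=\rho(\gamma)\Phi(\omega)$. A fundamental domain for Γ gives an equivariant map $r:\Omega\to\rho(\Gamma)$, and
$$\alpha(\lambda,\omega)=r(\lambda\omega)^{-1}r(\omega)$$
defines a cocycle $\alpha:\Lambda\times X\to G$.

Give $G$ left Haar measure, and put $W=(\Omega\times G)/\Gamma$, where $\gamma(\omega,g)=(\gamma\omega,\rho(\gamma)g)$. The map $(\omega,g)\mapsto(\Gamma\omega,r(\omega)^{-1}g)$ identifies $W$ with $X\times G$. In these coordinates, $\lambda(x,g)=(\lambda x,\alpha(\lambda,x)g)$.

**Definition.** A subgroup $\Sigma\le\Lambda$ is

* *ρ-bounded* if there is an equivariant Σ-invariant map $\Phi:\Omega\to\operatorname{Prob}(G)$;
* *ρ-amenable* if there are equivariant maps $\Phi_k:\Omega\to\operatorname{Prob}(G)$ with $\int_X\|\Phi_k(\sigma\omega)-\Phi_k(\omega)\|\to0$ for all $\sigma\in\Sigma$. The norm is total variation.

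Bounded implies amenable. We call ρ *elementary* if $\rho(\Gamma)$ preserves a probability measure on every nonempty compact metrizable $G$-space.

We use the following **limit principle**. For a compact metrizable $G$-space $K$, the maps $\Omega\to\operatorname{Prob}(K)$ form a weak\* compact subset of $L^1(\Omega,C(K))^*$. Suppose that, for all $\gamma\in\Gamma$ and $\sigma\in\Sigma$,
$$\nu_k(\gamma\sigma\omega)-\rho(\gamma)\nu_k(\omega)\to0$$
weak\*, in measure on sets of finite measure. Then every cluster point of $(\nu_k)$ is equivariant and Σ-invariant.

**Lemma 2.1.**

1. *If Σ is ρ-bounded, there is a Σ-invariant $f:W\to(0,\infty)$ with $\int_Gf(\omega,g)\,dg=1$.*

*Suppose now that Ω is ergodic and that $\Sigma,\Sigma'$ are normal in Λ.*

2. *If $L^1(W)$ or $L^2(W)$ contains a nonzero Σ-invariant function, then Σ is ρ-bounded.*
3. *If Σ and $\Sigma'$ are ρ-bounded, so is $\Sigma\Sigma'$.*
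4. *If Σ is not ρ-bounded, there are $\sigma_k\in\Sigma$ with $\alpha(\sigma_k,\cdot)\to\infty$ in measure. We call such a sequence escaping.*

*Proof.* Fix a bounded, continuous, strictly positive probability density κ on $G$.

(1) Take $f(\omega,g)=\int\kappa(h^{-1}g)\,d\Phi(\omega)(h)$.

(2) We may assume that the function $f$ is nonnegative and integrable. Choose summable weights $c_\lambda>0$. By normality, $f'=\sum_{\lambda\in\Lambda}c_\lambda f\circ\lambda$ is Σ-invariant. By ergodicity, $\int f'(\omega,g)\,dg>0$ almost everywhere. Normalizing $f'(\omega,g)\,dg$ gives $\Phi(\omega)$.

(3) By (1), there are strictly positive $\xi,\xi'\in L^2(W)$ invariant under Σ and $\Sigma'$ respectively. The projection $P$ onto the Σ-invariant vectors commutes with Λ. So $P\xi'$ is $\Sigma\Sigma'$-invariant, and $\langle P\xi',\xi\rangle=\langle\xi',\xi\rangle>0$. Apply (2).

(4) Put $\xi(x,g)=\kappa(g)^{1/2}$ on $X\times G$. If $\inf_\sigma\langle\xi\circ\sigma,\xi\rangle>0$, the vector of least norm in the closed convex hull of the Σ-orbit of ξ is nonzero and invariant. By (2), the infimum is therefore zero. Now $\langle\xi\circ\sigma,\xi\rangle=\int_X\phi(\alpha(\sigma,x))\,dx$, where $\phi(h)=\int\sqrt{\kappa(hg)\kappa(g)}\,dg$ is continuous and strictly positive. Hence a minimizing sequence is escaping. ∎

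**Lemma 2.2.** *Let $\Sigma\le\Lambda$ be ρ-amenable.*

1. *If $\Gamma_0\le\Gamma$ preserves a state on $L^\infty(\Omega)^\Sigma$, then $\rho|_{\Gamma_0}$ is elementary. In particular, if $\Sigma=\Lambda$, then ρ is elementary.*
2. *If $G$ is countable and ρ is onto with kernel $H$, then Σ preserves a state on $L^\infty(\Omega)^H$.*
3. *If $\Lambda=\Sigma\times\Sigma'$ and $\Sigma'$ is ρ-bounded, then ρ is elementary.*

*Proof.* Let $K$ be a nonempty compact metrizable $G$-space. Push the measures $\Phi_k(\omega)$ forward by an orbit map $G\to K$. The limit principle gives an equivariant Σ-invariant map $\nu:\Omega\to\operatorname{Prob}(K)$.

(1) Integration against ν is a unital positive Γ-equivariant map $C(K)\to L^\infty(\Omega)^\Sigma$. Compose it with the state. When $\Sigma=\Lambda$, use normalized integration over $\Omega/\Lambda$ as the state.

(2) The functions $f_k(\omega)=\Phi_k(\omega)(\{e\})$ are $H$-invariant and have integral $\mu(X)$ over $\Omega/H$. Moreover,
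$$\|f_k\circ\sigma-f_k\|_{L^1(\Omega/H)}=\int_X\|\Phi_k(\sigma\omega)-\Phi_k(\omega)\|\to0.$$
Any weak\* cluster point of the states $f_k/\mu(X)$ is Σ-invariant.

(3) Let $f$ be given by Lemma 2.1(1) for $\Sigma'$. By the mean ergodic theorem, there are convex combinations $T_k$ of elements of $\Sigma'$ that converge strongly on $L^2(W,f)$ to the projection onto the invariant functions. The maps $\nu_k=T_k\nu$ are equivariant and Σ-invariant.

Apply $T_k$ to the functions $(\omega,g)\mapsto\int\phi(g^{-1}z)\,d\nu(\omega)(z)$ on $W$, for φ in a countable dense subset of $C(K)$. Along a subsequence, we get $\nu_k(\sigma'\omega)-\nu_k(\omega)\to0$ weak\* almost everywhere, for every $\sigma'\in\Sigma'$. A cluster point of $(\nu_k)$ is therefore Λ-invariant. Its average over $\Omega/\Lambda$ is a $\rho(\Gamma)$-invariant probability measure on $K$. ∎

## 3. Commuting normal subgroups

For ρ of type (e), let $\bar\rho$ be its composition with $A\wr B\to B$. For the other types, put $\bar\rho=\rho$.

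**Proposition 3.1.** *Let Ω be an ergodic coupling of Γ and Λ, and let $\rho:\Gamma\to G$ have one of the five types. Let $\Sigma_1,\Sigma_2$ be commuting normal subgroups of Λ. Then:*

1. *$\bar\rho$ is not elementary.*
2. *Either $\Sigma_1$ is ρ-bounded or $\Sigma_2$ is $\bar\rho$-amenable.*
3. *If ρ has one of the types (b)–(e) and $\Lambda=\Sigma_1\times\Sigma_2$, then $\Sigma_1$ or $\Sigma_2$ is ρ-bounded.*

Part (1) follows from nonamenability for types (a) and (b), and is assumed in type (c). For types (d) and (e) it is checked below. For types (b), (c) and (d) we show that one of $\Sigma_1,\Sigma_2$ is always bounded, which gives both (2) and (3).

Normalize $\mu(X)=1$. For $\sigma\in\Sigma_1$ and $\tau\in\Sigma_2$, commutation gives
$$r(\sigma\tau\omega)=r(\sigma\omega)\,\alpha(\tau,\sigma\omega)^{-1}.\tag{3.1}$$
The distribution of $x\mapsto\alpha(\tau,\sigma x)$ does not depend on σ.

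### 3.1. Biexact groups

Biexactness provides a map $\beta:G\to\operatorname{Prob}(G)$ with $\|\beta(sgt)-s\beta(g)\|\to0$ as $g\to\infty$, for all $s,t\in G$ [BO, §15.1].

Suppose that $\Sigma_1$ is not bounded, and let $\sigma_k\in\Sigma_1$ be escaping. Put
$$g_k(\omega)=\alpha(\sigma_k,\omega)^{-1},\qquad\Phi_k(\omega)=r(\omega)\beta(g_k(\omega)).$$
The maps $\Phi_k$ are equivariant. For $\tau\in\Sigma_2$, (3.1) gives
$$\|\Phi_k(\tau\omega)-\Phi_k(\omega)\|=\|\beta(sg_kt_k)-s\beta(g_k)\|,\qquad s=\alpha(\tau,\omega),\quad t_k=\alpha(\tau,\sigma_k\omega)^{-1}.$$
Outside sets of uniformly small measure, $s$ and $t_k$ lie in a fixed finite set. Since $g_k\to\infty$ in measure, the right side tends to zero in measure. So $\Sigma_2$ is amenable.

### 3.2. The class $\mathscr M$

Let $G\in\mathscr M$ and $M=L(G)$, with canonical unitaries $v_g$. The definition [Dr, Definition 3.3] provides a tracial algebra $\tilde M\supset M$, a pointwise continuous one-parameter group $(\theta_t)$ of trace-preserving automorphisms of $\tilde M$, and a subalgebra $M_0\subset M$. Put $\mathcal K=L^2(\tilde M)\ominus L^2(M)$. We use the following properties. Popa's intertwining relation $\prec$ and relative amenability are as in [Dr, §2].

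* **(M1)** Let $N$ be tracial, and let $P_1,P_2\subset N\bar\otimes M$ commute, with $P_2$ strongly nonamenable relative to $N$. Then $\mathrm{id}\otimes\theta_t\to\mathrm{id}$ uniformly in $\|\cdot\|_2$ on the unit ball of $P_1$. If also $P_1\not\prec N$, then $P_1\not\prec N\bar\otimes M_0$. [Dr, Remark 3.4 and Definition 3.3]
* **(M2)** If $x_k\in M$ are contractions with $\|E_{M_0}(ax_kb)\|_2\to0$ for all $a,b\in M$, then $\sup_{y\in M,\|y\|\le1}|\langle x_k\xi y,\eta\rangle|\to0$ for all $\xi,\eta\in\mathcal K$. [Dr, Definition 3.3]
* **(M3)** $\|\theta_{2t}(x)-x\|_2\le2\|\theta_t(x)-E_M\theta_t(x)\|_2$ for $x\in M$. [Po, Lemma 2.1]
* **(M4)** $\sup_g\|\theta_t(v_g)-v_g\|_2$ does not tend to zero as $t\to0$. [Dr, Definition 3.1 and Proposition 3.2]

Suppose that $\Sigma_1$ is not bounded and $\Sigma_2$ is not amenable. Let $N=L^\infty(X)\rtimes\Lambda$, with canonical unitaries $u_\lambda$. Define $a_\lambda\in L^\infty(X)\bar\otimes M$ by $a_\lambda(x)=v_{\alpha(\lambda,x)}$. Then $w_\lambda=u_\lambda a_\lambda$ is a unitary representation of Λ in $N\bar\otimes M$. Put $P_j=w(\Sigma_j)''$.

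*Step 1: $P_2$ is strongly nonamenable relative to $N$.* Otherwise there is a $P_2$-central state on $N\bar\otimes B(\ell^2G)$ that is normal on $N\bar\otimes M$. Conjugation by $w_\lambda$ implements the Λ-action on $L^\infty(X\times G)$. So we obtain a $\Sigma_2$-invariant state on $L^\infty(W)$ that is normal on $L^\infty(X)$. After averaging its Λ-translates with positive weights, we may assume that its density $h$ on $X$ is strictly positive.

Day's convexity argument gives $f_k\in L^1(W)_+$ with $\|f_k\circ\tau-f_k\|_1\to0$ for $\tau\in\Sigma_2$, and $\sum_gf_k(\cdot,g)\to h$ in $L^1(X)$. Normalize $f_k(\omega,\cdot)$ to a probability measure $\Phi_k(\omega)$, using $\delta_{r(\omega)}$ where it vanishes. Since $h>0$, we have $\|\Phi_k(\tau\omega)-\Phi_k(\omega)\|\to0$ in measure. So $\Sigma_2$ is amenable, a contradiction.

*Step 2: uniform convergence on $w(\Lambda)$.* An escaping sequence in $\Sigma_1$ shows that $P_1\not\prec N$. By (M1),
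$$\varepsilon_t:=\sup_{\sigma\in\Sigma_1}\|(\mathrm{id}\otimes\theta_t)(w_\sigma)-w_\sigma\|_2\to0,$$
and $P_1\not\prec N\bar\otimes M_0$. Popa's criterion [Dr, Theorem 2.1] then gives $\sigma_k\in\Sigma_1$ with
$$\int_X\|E_{M_0}(a\,v_{\alpha(\sigma_k,x)}\,b)\|_2^2\,dx\to0\qquad(a,b\in M).$$
By separability, after passing to a subsequence, $(v_{\alpha(\sigma_k,x)})_k$ satisfies the hypothesis of (M2) for almost every $x$.

Fix $\lambda\in\Lambda$ and $t$, and put $\sigma_k'=\lambda^{-1}\sigma_k\lambda\in\Sigma_1$. Let δ be the component of $(\mathrm{id}\otimes\theta_t)(w_\lambda)$ orthogonal to $L^2(N\bar\otimes M)$. Then $\delta=u_\lambda\zeta$, where $\zeta:X\to\mathcal K$ is bounded and takes countably many values. Since $w_{\sigma_k}w_\lambda w_{\sigma_k'}^*=w_\lambda$,
$$\|w_{\sigma_k}\delta w_{\sigma_k'}^*-\delta\|_2\le2\varepsilon_t.$$
On the other hand,
$$\langle w_{\sigma_k}\delta w_{\sigma_k'}^*,\delta\rangle=\int_X\big\langle v_{\alpha(\sigma_k,\lambda x)}\,\zeta(x)\,v_{\alpha(\sigma_k',x)}^*,\ \zeta(\sigma_k'x)\big\rangle\,dx.$$
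Outside sets of uniformly small measure, $\zeta(\sigma_k'x)$ lies in a fixed finite set. So the integral tends to zero by (M2), and $\|\delta\|_2\le\sqrt2\,\varepsilon_t$. By (M3),
$$\sup_{\lambda\in\Lambda}\int_X\|\theta_t(v_{\alpha(\lambda,x)})-v_{\alpha(\lambda,x)}\|_2^2\,dx\to0\quad\text{as }t\to0.\tag{3.2}$$

*Step 3: uniform convergence on $G$.* Let $\pi_t(g)\xi=\theta_t(v_g)\xi v_g^*$, a unitary representation of $G$ on $L^2(\tilde M)$. The group Λ acts unitarily on the space of $\pi_t$-equivariant maps $\Omega\to L^2(\tilde M)$ that are square integrable over $X$. By (3.2), the vector $\xi_t^0(\omega)=\pi_t(r(\omega))1$ is uniformly almost invariant. Hence there are Λ-invariant vectors $\xi_t$ with $\|\xi_t-\xi^0_t\|\to0$.

Since $\xi_t^0\to1$ pointwise, $\xi_t\to1$ in measure on every subset of Ω of finite measure, and hence on $\Omega/\Lambda$. Fix $\varepsilon>0$. For small $t$, the set $\{\|\xi_t-1\|_2<\varepsilon\}$ has more than half the measure of $\Omega/\Lambda$, so it meets each of its Γ-translates. Equivariance gives $\|\pi_t(g)1-1\|_2<2\varepsilon$ for all $g\in G$. This contradicts (M4).

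### 3.3. The class $\mathcal C$

We use two results on separable unitary representations of countable groups.

* For $\Sigma\lhd\Lambda$, with centralizer $Z_\Lambda(\Sigma)$, there is an exact sequence
$$0\to H_b^2(\Lambda/\Sigma,\mathcal E^\Sigma)\to H_b^2(\Lambda,\mathcal E)\to H_b^2(\Sigma,\mathcal E^{Z_\Lambda(\Sigma)}).$$
This is [BM, Theorem 13]. Finite generation is unnecessary by [Ka].
* Let $\mathcal H$ be a representation of Γ, and let $\mathcal E$ be the Λ-representation on equivariant maps $\Omega\to\mathcal H$ that are square integrable over $X$. Then $H_b^2(\Gamma,\mathcal H)$ injects into $H_b^2(\Lambda,\mathcal E)$ [MS, Theorem 4.4].

Take a separable mixing representation $(\pi,\mathcal H)$ of $G$ with $H_b^2(G,\mathcal H)\ne0$. The first result, applied to $\ker\rho\lhd\Gamma$, gives $H_b^2(\Gamma,\mathcal H)\neq0$. The second gives $H_b^2(\Lambda,\mathcal E)\ne0$. Applying the first result to $\Sigma_1\lhd\Lambda$, we find that $\mathcal E^{\Sigma_j}\ne0$ for some $j$.

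There is a $G$-equivariant Borel map $\mathcal H\setminus\{0\}\to\operatorname{Prob}(G)$. To define it, fix an orthonormal basis $(e_l)$. Given $v\neq0$, take the least $l$ for which $g\mapsto|\langle v,\pi(g)e_l\rangle|$ is not identically zero. By mixing, this function attains its maximum on a finite set, and we take the uniform measure on that set.

Composing this map with a nonzero element of $\mathcal E^{\Sigma_j}$, and extending by zero, gives a nonzero $\Sigma_j$-invariant function in $L^1(W)$. By Lemma 2.1(2), $\Sigma_j$ is bounded.

### 3.4. Convergence groups and algebraic groups

**Lemma 3.2.** *Let ρ have type (c) or (d). Then ρ is not elementary. Moreover, there are a compact metrizable $G$-space $K$, a Borel map $\eta:G\to\operatorname{Prob}(K)$, and a $G$-invariant family $\mathscr T$ of closed subsets of $K$, compact in the Hausdorff metric, such that:*

* **(D1)** *$\eta(sgt)-s\eta(g)\to0$ weak\* as $g\to\infty$, uniformly for $s,t$ in compact sets.*
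* **(D2)** *Every sequence $g_q\to\infty$ has a subsequence along which, for some $T\in\mathscr T$, $\operatorname{dist}(g_qz,T)\to0$ for all $z\in K$.*
* **(D3)** *The space of nonempty closed subsets of members of $\mathscr T$ carries no $\rho(\Gamma)$-invariant probability measure.*

*Proof.* In type (c), take the given $K$. It is uncountable, since otherwise its last nonempty Cantor–Bendixson derivative would be a finite invariant set. Let $\eta(g)=g\eta_0$ with $\eta_0$ atomless, and let $\mathscr T$ consist of the sets with one or two points. The convergence property gives (D1) and (D2). An invariant random member of $\mathscr T$ would give an invariant probability measure on $K$, so (D3) holds.

In type (d), all representations below are $k$-rational. They have determinant one. Let $\mathbf S$ be a maximal $k$-split torus. The Cartan decomposition gives $G=C\,\mathbf S(k)\,C$ with $C$ compact.

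Let $U$ be a nontrivial representation. Its kernel is finite, so its weights span the real character space of $\mathbf S$, and $\|g\|_U\to\infty$ as $g\to\infty$. Given $g_q\to\infty$, pass to a subsequence along which rescalings of $g_q$ converge to a nonzero singular endomorphism $R$, and $g_q\ker R$ converges to a subspace $U'$. Then
$$\text{for every }z\in\mathbb P(U),\text{ all limit points of }g_qz\text{ lie in }\mathbb P(\operatorname{im}R)\cup\mathbb P(U').\tag{3.3}$$

*Claim (Furstenberg).* For every representation $U$, every finite $\rho(\Gamma)$-invariant measure on $\mathbb P(U)$ is carried by the $G$-fixed points.

We argue by induction on $\dim U$, and may assume that $U$ is nontrivial. By (3.3) for a divergent sequence in $\rho(\Gamma)$, the support lies in two proper subspaces. The smallest finite union of projective subspaces containing the support is $\rho(\Gamma)$-invariant. Each of its maximal subspaces is proper and is invariant under a finite index subgroup of $\rho(\Gamma)$. That subgroup is still Zariski dense, so these subspaces are subrepresentations. The induction hypothesis applies to each of them, proving the claim.

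Embed $\mathbf G$ as a closed subgroup of $\mathrm{SL}(V)$. Let $U_1,\dots,U_p$ be the composition factors of dimension at least two of the exterior powers of $V$. Put $K=\bigsqcup_l\mathbb P(U_l)$. Let $\mathscr T$ consist of the sets that meet each $\mathbb P(U_l)$ in a union of two hyperplanes, possibly equal. Then (3.3) gives (D2). Since $K$ has no fixed point, the claim shows that ρ is not elementary.

For (D1), put
$$d_l(g)=\log^+\frac{\|g\|_{U_l}^2}{\|g\|_{\wedge^2U_l}},\qquad d=\sum_ld_l.$$
Multiplying $g$ on either side by elements of a compact set changes $d_l$ by a bounded amount. For $a\in\mathbf S(k)$, up to a bounded error, $d_l(a)$ is the logarithm of the ratio of the two largest absolute values of eigenvalues of $a$ on $U_l$, counted with multiplicity.

We check that $d(g)\to\infty$ as $g\to\infty$. If $a\in\mathbf S(k)$ is large, the ordered absolute values of its eigenvalues on $V$ have a large ratio between some consecutive positions $j$ and $j+1$. The top weight of $a$ on $\wedge^jV$ then dominates all the others by that ratio. This weight is nontrivial, so the composition factor containing it is some $U_l$, and $d_l(a)$ is large.

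Choose $\eta_l\in\operatorname{Prob}(\mathbb P(U_l))$ vanishing on all hyperplanes, and set
$$\eta(g)=\sum_l\frac{1+d_l(g)}{p+d(g)}\,g\eta_l.$$
The coefficients are asymptotically unchanged by bounded left and right multiplication. Let $g_q\to\infty$ and $t_q\to t$. After passing to a subsequence, for each $l$ either the $l$-th coefficient tends to zero, or rescalings of $g_q$ converge on $U_l$ to a map of rank one. In the second case, $g_qt_q\eta_l$ and $g_q\eta_l$ converge to the same point mass. This proves (D1).

Finally, suppose that an invariant random set $E$ violates (D3). For some $l$, with positive probability, $E$ meets $\mathbb P(U_l)$. On this event, let $I$ be the space of quadratic forms on $U_l$ vanishing on $E\cap\mathbb P(U_l)$. It contains a product $\ell\ell'$ of nonzero linear forms. By the claim and the Plücker embedding, $I$ is almost surely $G$-invariant.

So for $[u]\in E\cap\mathbb P(U_l)$ we have $\ell(gu)\ell'(gu)=0$ for all $g\in G$. Since $G$ is Zariski dense in the connected group $\mathbf G$, one factor vanishes identically. This contradicts the irreducibility of $U_l$. ∎

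Now suppose that neither $\Sigma_1$ nor $\Sigma_2$ is bounded. Take escaping sequences $\sigma_k\in\Sigma_1$ and $\tau_k\in\Sigma_2$. By (3.1) and (D1), the limit principle applies to the maps $\omega\mapsto\eta(r(\sigma_k\omega))$. It gives an equivariant $\Sigma_2$-invariant map $\nu:\Omega\to\operatorname{Prob}(K)$. By normality, every $\nu\circ\lambda$ is also $\Sigma_2$-invariant.

Let $Z=\operatorname{Prob}(K)^\Lambda$, a compact metrizable $G$-space. Let $Z_0$ be the set of families supported on a common member of $\mathscr T$. It is closed and $G$-invariant. By (D2), $\operatorname{dist}(gz,Z_0)\to0$ as $g\to\infty$, for every $z\in Z$.

The map $\psi(\omega)=r(\omega)^{-1}(\nu(\lambda\omega))_{\lambda\in\Lambda}$ descends to $X$, and $\psi(\tau x)=\alpha(\tau,x)\psi(x)$ for $\tau\in\Sigma_2$. Since $\tau_k$ preserves the measure on $X$,
$$\int_X\operatorname{dist}(\psi(x),Z_0)\,dx=\int_X\operatorname{dist}\big(\alpha(\tau_k,x)\psi(x),Z_0\big)\,dx\longrightarrow0.$$
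So ψ takes values in $Z_0$. Hence $E(\omega)=\overline{\bigcup_\lambda\operatorname{supp}\nu(\lambda\omega)}$ lies in a member of $\mathscr T$. The map $E$ is equivariant and Λ-invariant, so its distribution on $\Omega/\Lambda$ contradicts (D3).

### 3.5. Wreath products

Let $G=A\wr B$, and let χ be a homomorphism of type (b), (c) or (d) defined on $B$. Since χ is not elementary, $B$ is nonamenable. This proves (1).

For (2), let Λ act on $X\times G/B$ through α. There are two cases.

*Suppose that $L^2(X\times G/B)$ has a nonzero $\Sigma_1$-invariant vector.* As in Lemma 2.1(2), there is an equivariant $\Sigma_1$-invariant map $\Omega\to\operatorname{Prob}(G/B)$. Let $E(\omega)$ be the finite set of its largest atoms. The map $E$ is not Λ-invariant, since the infinite transitive $G$-set $G/B$ has no invariant probability measure.

So for some λ, the $\Sigma_1$-invariant finite set $E(\omega)\cup E(\lambda\omega)$ has at least two points, for ω in a nonnull set. Finite subsets of $G/B$ with at least two points have finite stabilizers, because an element of $B$ fixing $fB$, with $1\ne f\in A^{(B)}$, preserves $\operatorname{supp}f$. The $G$-set of such subsets therefore maps equivariantly to $\operatorname{Prob}(G)$. By Lemma 2.1(2), $\Sigma_1$ is ρ-bounded.

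*Suppose that there is no such vector.* The argument of Lemma 2.1(4), with a strictly positive vector in $\ell^2(G/B)$, gives $\sigma_k\in\Sigma_1$ with
$$\mu\{x:\alpha(\sigma_k,x)\in sBt\}\to0\qquad(s,t\in G).$$
Fix proper length functions on $A$ and $B$. Following Ozawa [BO, §15.3], for $g=fb$ with $f\in A^{(B)}$ and $b\in B$, define $\zeta(g)\in\ell^1(B)$ by
$$\zeta(g)(h)=\min(|h|,|b^{-1}h|)+|f(h)|\quad\text{for }h\in\operatorname{supp}f,$$
and by zero elsewhere. Write $\bar s$ for the image in $B$ of $s\in G$. Checking multiplication by elements of $B$ and of $A^{(B)}$ separately gives
$$\|\zeta(sgt)-\bar s\,\zeta(g)\|_1\le C_{s,t}\,(1+|\operatorname{supp}f|).$$

Suppose that $\|\zeta(g)\|_1\le R(1+|\operatorname{supp}f|)$. Only boundedly many points of the support contribute at most $2R$. So $|\operatorname{supp}f|$, and hence $\|\zeta(g)\|_1$, is bounded in terms of $R$. It follows that $g\in FBF$ for a finite set $F$ depending only on $R$.

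Thus $\beta=\zeta/\|\zeta\|_1$, defined arbitrarily on $B$, satisfies $\|\beta(sgt)-\bar s\beta(g)\|\to0$ as $g$ leaves all sets $FBF$ with $F$ finite. The computation in §3.1 now shows that $\Sigma_2$ is $\bar\rho$-amenable. This proves (2).

For (3), suppose that neither $\Sigma_j$ is ρ-bounded. By (2), both are $\bar\rho$-amenable, hence $\chi\bar\rho$-amenable. By §3.3 or §3.4, one of them is $\chi\bar\rho$-bounded. Lemma 2.2(3) then makes $\chi\bar\rho$ elementary, a contradiction. This completes the proof of Proposition 3.1. ∎

## 4. Each coordinate belongs to one factor

In type (a), Proposition 3.1 leaves open the possibility that both factors of Λ are amenable and unbounded. We exclude it by reading a coupling in both directions.

**Lemma 4.1.** *Let Θ be an ergodic coupling of Γ and $\Gamma'$. Let ρ be a homomorphism of Γ onto a countable group, and let $N\lhd\Gamma$ commute with $H=\ker\rho$. Let $\rho':\Gamma'\to G'$ have one of the five types, and let $\Gamma_0'\le\Gamma'$ satisfy $\rho'(\Gamma_0')=\rho'(\Gamma')$.*

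*If $\Gamma_0'$ is ρ-amenable, then $N$ is $\rho'$-bounded.*

*Proof.* By Lemma 2.2(2), $\Gamma_0'$ preserves a state on $L^\infty(\Theta)^H$. Now exchange the roles of Γ and $\Gamma'$. By Lemma 2.2(1) and Proposition 3.1(1), $H$ is not $\bar\rho'$-amenable. Proposition 3.1(2), applied to $N$ and $H$, shows that $N$ is $\rho'$-bounded. ∎

**Proposition 4.2.** *Let $\Gamma<G=G_1\times\dots\times G_n$ be admissible, and let Ω be an ergodic coupling of Γ and $\Lambda=\Lambda_1\times\Lambda_2$. For every $i$, one of $\Lambda_1,\Lambda_2$ is $\rho_i$-bounded.*

*Proof.* Suppose not. By Proposition 3.1, the coordinate $i$ has type (a), and both $\Lambda_1$ and $\Lambda_2$ are $\rho_i$-amenable.

Let $(\lambda_1\lambda_2,\lambda_1'\lambda_2')\in\Lambda\times\Lambda$ act on the four coordinates of $\Omega^4$ by
$$(\lambda_1\lambda_2',\ \ \lambda_1'\lambda_2,\ \ \lambda_1\lambda_2,\ \ \lambda_1'\lambda_2').$$
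Let $\Gamma^{(q)}$ be the copy of Γ acting on the $q$-th coordinate. The quotient $\Theta_0=\Omega^4/(\Lambda\times\Lambda)$ is a composition of two couplings. So it is a coupling of $\Gamma^{(1)}\times\Gamma^{(2)}$ and $\Gamma'=\Gamma^{(3)}\times\Gamma^{(4)}$.

Choose a fundamental domain $Y\subset\Omega$ for Λ. Define $c=(c_1,c_2):\Gamma\times Y\to\Lambda$ by requiring that $\gamma\cdot y:=c(\gamma,y)\gamma y$ lie in $Y$. Identify $\Theta_0$ with $\Omega^2\times Y^2$. An element γ of $\Gamma^{(3)}$, respectively $\Gamma^{(4)}$, sends $(\omega,\omega',y,y')$ to
$$(c_1(\gamma,y)\omega,\ c_2(\gamma,y)\omega',\ \gamma\cdot y,\ y'),\quad\text{respectively}\quad(c_2(\gamma,y')\omega,\ c_1(\gamma,y')\omega',\ y,\ \gamma\cdot y').$$
So $\Gamma^{(3)}$ moves the first coordinate only through $\Lambda_1$, and $\Gamma^{(4)}$ moves it only through $\Lambda_2$.

Let $\rho:\Gamma^{(1)}\times\Gamma^{(2)}\to G_i$ be $\rho_i$ applied to the first component. Regard the maps witnessing the $\rho_i$-amenability of $\Lambda_1$ as functions of the first coordinate of $\Omega^2\times Y^2$. By dominated convergence, they witness that $\Gamma^{(3)}$ is ρ-amenable. Using $\Lambda_2$ instead, $\Gamma^{(4)}$ is ρ-amenable.

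Pass to subsequences along which the errors tend to zero almost everywhere. Both conclusions then hold in almost every ergodic component of $\Theta_0$. Fix such a component Θ.

The group $N=\Gamma^{(1)}\cap G_i$ is infinite and normal, and it commutes with $\ker\rho$. By Lemma 4.1, it is bounded for each of the $2n$ coordinate projections of $\Gamma'$. Taking product measures gives a $\Gamma'$-equivariant $N$-invariant map $\Phi:\Theta\to\operatorname{Prob}(G\times G)$.

Let $D$ be a Borel fundamental domain for the discrete subgroup $\Gamma'<G\times G$. The function $f(\theta)=\Phi(\theta)(D)$ is $N$-invariant and satisfies $\sum_{\gamma'\in\Gamma'}f(\gamma'\theta)=1$. So it is nonzero and integrable on Θ. This is impossible, because the infinite group $N$ acts on Θ with a fundamental domain. ∎

## 5. From boundedness to lattices

**Proposition 5.1.** *Let $L=L_1\times\dots\times L_m$ be a product of lcsc groups, and let $\Gamma<L$ be discrete with dense projections $p_j:\Gamma\to L_j$. Let Ω be an ergodic coupling of Γ and $\Lambda=\Lambda_1\times\dots\times\Lambda_m$. Suppose that $\Lambda_{\hat\jmath}=\prod_{k\ne j}\Lambda_k$ is $p_j$-bounded for every $j$.*

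*Then Γ is a lattice in $L$, and $\Lambda_j\sim L_j$ for every $j$.*

*Proof.* Put $Y=\Omega/\Lambda$ and normalize $\mu(Y)=1$. Let $D$ be a Borel fundamental domain for the left action of Γ on $L$. The group $\Gamma\times\Lambda$ acts on $\Omega\times L$ with a fundamental domain identified with $Y\times D$. So Λ has a fundamental domain in $W=(\Omega\times L)/\Gamma$, and the quotient is $Z=(Y\times L)/\Gamma$.

Lemma 2.1(1) gives functions $f_j:\Omega\times L_j\to(0,\infty)$, invariant under Γ and $\Lambda_{\hat\jmath}$, with $\int f_j(\omega,l)\,dl=1$. Put
$$F_j(\omega,l)=\sum_{\lambda\in\Lambda_j}f_j(\lambda\omega,l)\in(0,\infty].$$
This is a Γ-invariant function on $Y\times L_j$. Regard $f_j$ as a function on $W$, and $F_j$ as a function on $Z$. Summing over Λ gives
$$\int_Z\prod_jF_j=\int_W\prod_jf_j=\mu(\Omega/\Gamma)<\infty.\tag{5.1}$$

*Γ is a lattice.* For $\delta>0$, the function $l\mapsto\mu\{y:F_j(y,l)>\delta\}$ on $L_j$ is invariant under the dense subgroup $p_j(\Gamma)$. It is therefore almost everywhere constant. Since $F_j>0$, we can choose δ so that each of these $m$ constants exceeds $1-\frac1{2m}$. Then
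$$\int_Y\prod_jF_j(y,l_j)\,dy\ge\frac{\delta^m}{2}\qquad\text{for almost every }(l_1,\dots,l_m)\in L.$$
By (5.1), $D$ has finite Haar measure. Hence Γ is a lattice, and the $L_j$ are unimodular.

*Each $F_j$ is integrable.* The group $L$ acts on $W$ and $Z$ by right translations, preserving the measures. The space $Z$ has finite measure. It is $L$-ergodic because $Y$ is Γ-ergodic. Write $\mathbb E$ for normalized integration over $Z$.

The function $F_j$ is invariant under $L_k$ for $k\ne j$. So the conditional expectation of any bounded function of $F_j$ onto the $L_j$-invariant functions is $L$-invariant, hence constant. Since the other $F_k$ are $L_j$-invariant, the functions $F_1,\dots,F_m$ are independent. By (5.1), $\prod_j\mathbb EF_j<\infty$. Every factor is positive, so every factor is finite.

*The couplings.* Fix $j$, and multiply the measure on $W$ by $\prod_{k\ne j}f_k$. The new measure is invariant under $\Lambda_j\times L_j$. A fundamental domain $X\subset\Omega$ for Γ identifies $W$ with
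$$\Big(X\times\prod_{k\ne j}L_k\Big)\times L_j,$$
and the new measure is the product of a finite measure and Haar measure on $L_j$. A fundamental domain for $\Lambda_j$ has new measure $\int_Z\prod_{k\ne j}F_k$, which is finite by independence. So $W$ with this measure is a coupling of $\Lambda_j$ and $L_j$. ∎

### Proof of Theorem A

If (1) and (2) hold, then $\Gamma\sim\prod_jL_{S_j}\sim\prod_j\Lambda_j$.

Conversely, take an ergodic coupling. For each $i$ there is an index $j(i)$ such that $\prod_{k\neq j(i)}\Lambda_k$ is $\rho_i$-bounded. Indeed, if some $\Lambda_j$ is not $\rho_i$-bounded, then $j(i)=j$ works by Proposition 4.2. Otherwise any index works by Lemma 2.1(3).

Put $S_j=\{i:j(i)=j\}$. Taking product measures gives an equivariant $\Lambda_{\hat\jmath}$-invariant map $\Omega\to\operatorname{Prob}(\prod_{i\in S_j}G_i)$. A Borel cross-section for the closed subgroup $L_{S_j}$ gives a left $L_{S_j}$-equivariant Borel map $\prod_{i\in S_j}G_i\to L_{S_j}$. Pushing forward shows that $\Lambda_{\hat\jmath}$ is bounded for the projection $\Gamma\to L_{S_j}$. Now apply Proposition 5.1. ∎

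### Proof of Corollary B

We may assume that the $\Gamma_i$ are basic. Their product is then admissible, with $L_S=\prod_{i\in S}\Gamma_i$. Apply Theorem A. An empty part would force the corresponding $\Lambda_j$ to be finite. ∎

### Proof of Corollary C

(1) Suppose that Γ is measure equivalent to a product of $m$ infinite groups. The groups $L_{S_j}$ in Theorem A are discrete and infinite, so Γ has finite index in their product. Then $\prod_j(\Gamma\cap L_{S_j})$ has finite index in Γ. The converse is clear.

The kernel of the map $F_2^n\to\mathbb Z$ sending every generator to $1$ surjects onto every proper subproduct and has infinite index. So no partition into two nonempty parts satisfies Theorem A(1).

(2) Each $G_i$ is the identity component of the real points of an $\mathbb R$-simple algebraic group. Both projections have type (d), and $L_{\{i\}}=G_i$. Theorem A gives one direction. The other holds because each $G_i$ contains a lattice.

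(3) Let $\mathbf H$ be the Zariski closure of the group Γ, and let $\mathbf G$ be the adjoint semisimple quotient of $\mathbf H^\circ$. The kernel of $\mathbf H^\circ\to\mathbf G$ is solvable and normal in $\mathbf H$, so it meets Γ in a finite group. Choose a number field $F$ over which $\mathbf G$ is a product of absolutely simple groups $\mathbf G_s$, and such that $\mathbf G(F)$ contains the image of $\Gamma\cap\mathbf H^\circ$.

This image is Zariski dense and finitely generated. It therefore consists of $T$-integral points for a finite set of places $T$ containing the archimedean ones, and it is discrete in $\prod_s\prod_{v\in T}\mathbf G_s(F_v)$. Delete the coordinates with relatively compact projection. This preserves discreteness and introduces only a finite kernel. The remaining coordinates have type (d). ∎

## 6. Cancellation

**Lemma 6.1.** *Let a countable group $P$ act on a standard σ-finite measure space $Z$, preserving the measure. Suppose that $f\in L^1(Z)_+$ satisfies $\sum_{p\in P}f(pz)=1$. Then for every free probability measure-preserving action of $P$ on a standard space $T$, the diagonal action on $Z\times T$ has a fundamental domain of finite measure.*

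*Proof.* The diagonal action is free. On almost every orbit, $f$ attains its maximum on a finite set. Select the least point of that set in a fixed Borel linear order. This gives a fundamental domain, and its measure is $\int f$. ∎

Let $Q$ be basic, with its discrete embedding $Q<G$. In a coupling of $Q\times H$, say that a subgroup on the other side is *bounded in $Q$*, or *amenable in $Q$*, if it has that property for the projection $Q\times H\to Q$. There is a $Q$-equivariant Borel map $G\to Q$, so it makes no difference whether we regard the target as $Q$ or as $G$. By Proposition 3.1(1), $Q$ is nonamenable.

**Proposition 6.2.** *Let $Q,Q'$ be basic, let $H,H'$ be countable, and let Ω be an ergodic coupling of $Q\times H$ and $Q'\times H'$. Then one of the following holds.*

* **(I)** *$H'$ is bounded in $Q$, and $H$ is bounded in $Q'$.*
* **(II)** *$Q'$ is bounded in $Q$, and $Q$ is bounded in $Q'$.*

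*In case (I), $Q\sim Q'$ and $H\sim H'$. In case (II), if $Q\cong Q'$, then $H\sim H'$.*

*Proof.* Suppose that $Q'$ is amenable in $Q$. Lemma 4.1 with $N=Q$ shows that $Q$ is bounded, hence amenable, in $Q'$. The same lemma in the opposite direction shows that $Q'$ is bounded in $Q$. So (II) holds. By symmetry, (II) also holds if $Q$ is amenable in $Q'$. If neither is amenable in the other, then (I) holds, by Proposition 3.1(2) in type (a) and by Proposition 3.1(3) in the other types.

*Case (I).* Evaluate the functions from Lemma 2.1(1) at the identity. This gives strictly positive $H\times H'$-invariant functions $f,f'$ on Ω with
$$\sum_{q\in Q}f(q\omega)=1=\sum_{q'\in Q'}f'(q'\omega).\tag{6.1}$$
In particular, $\int_{\Omega/H}f$ and $\int_{\Omega/H'}f'$ are finite. So $(\Omega,\min(f,f')\mu)$ is a coupling of $H$ and $H'$.

Let $Z$ be the space of ergodic components of the $H\times H'$-action. It carries two equivalent $Q\times Q'$-invariant measures, given on invariant subsets $E\subset\Omega$ by $\mu(E/H)$ and $\mu(E/H')$. They are σ-finite, because $f$ and $f'$, respectively, are strictly positive and integrable. By ergodicity, the two measures are proportional.

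Thus $f$ and $f'$ are integrable for the same invariant measure on $Z$. By (6.1) and Lemma 6.1, the product of $Z$ with a free probability measure-preserving action of $Q\times Q'$ is a coupling of $Q$ and $Q'$.

*Case (II).* There are again nonnegative functions satisfying (6.1). This time $f$ is $H\times Q'$-invariant and $f'$ is $H'\times Q$-invariant. Let $\Delta<Q\times Q'$ be the graph of an isomorphism $Q\to Q'$.

Choose a fundamental domain $E\subset\Omega$ for $H$. The function $f1_E$ is integrable, and the invariance of $f$ gives
$$\sum_{\delta\in\Delta}\sum_{h\in H}(f1_E)(\delta h\omega)=\sum_{\delta\in\Delta}f(\delta\omega)=\sum_{q\in Q}f(q\omega)=1.$$
Symmetrically, $f'$ gives such a function for $\Delta\times H'$.

Let $T$ be a free probability measure-preserving action of $\Delta\times H\times H'$. By Lemma 6.1, both $\Delta\times H$ and $\Delta\times H'$ have fundamental domains of finite measure in $\Omega\times T$. Therefore $(\Omega\times T)/\Delta$ is a coupling of $H$ and $H'$. ∎

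### Proof of Theorem D

(1) One direction is immediate. For the other, replace Γ by a measure equivalent product of basic groups. Cancel the factors one at a time, using Proposition 6.2 with $Q'=Q$.

(2) Fix an ergodic coupling of $\bigoplus_i\Gamma_i$ and $\Lambda=\bigoplus_j\Lambda_j$. Call $i$ and $j$ *matched* if case (I) of Proposition 6.2 holds for $Q=\Gamma_i$ and $Q'=\Lambda_j$. Matched summands are measure equivalent.

Suppose that $i$ is matched with no $j$. Then every $\Lambda_j$ is bounded in $\Gamma_i$. By Lemma 2.1(3), so is every finite sum of them. Hence Λ is amenable in $\Gamma_i$. This contradicts Lemma 2.2(1), since $\Gamma_i$ is nonamenable.

Suppose that $i$ is matched with distinct indices $j$ and $j'$. Then $\bigoplus_{k\neq j}\Lambda_k$ and $\bigoplus_{k\ne j'}\Lambda_k$ are both bounded in $\Gamma_i$. Their product is Λ, which gives the same contradiction.

By symmetry, matching is a bijection between $I$ and $J$. ∎
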